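\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\id}{{\rm id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Boundary maps of pseudo-rotations]
{Boundary maps of pseudo-rotations and growth sequences of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A pseudo-rotation is an area preserving diffeomorphism of the closed disc whose only periodic point is the centre. On the boundary it induces a circle diffeomorphism with irrational rotation number. Fayad and Krikorian asked which circle diffeomorphisms arise in this way.

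We answer this question in the $C^\infty$ category: they are exactly the diffeomorphisms $g$ without periodic points for which $\sup Dg^{\pm n}$ grows more slowly than every positive power of $n$. For each Liouville rotation number they form a dense meagre set, and every smooth area preserving extension of one of the remaining diffeomorphisms has infinitely many periodic points.

Our extensions are obtained from a conjugacy of the open disc. Thus the interior dynamics can be taken to be a rotation or, in the Liouville case, weakly mixing.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

\noindent
The behaviour of a smooth circle diffeomorphism without periodic points depends heavily on the arithmetic of its rotation number. If this number is diophantine, the diffeomorphism is smoothly conjugate to a rotation, by the theorem of Herman and Yoccoz \cite{H,Y1}. If it is a Liouville number, the invariant measure may be singular, the derivatives of the iterates may be unbounded, and the centraliser may be cyclic. We refer to \cite{H,Y2} for these phenomena.

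The conservative analogues of such maps in dimension two are the {\it pseudo-rotations}, that is, the area preserving diffeomorphisms of the closed disc $\D$ whose only periodic point is the centre. Ergodic examples go back to Anosov and Katok \cite{AK}, and Fayad and Saprykina \cite{FSa} obtained weakly mixing ones for every Liouville rotation number. On the other hand, Bramham \cite{Br} and Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ} showed that the iterates of a pseudo-rotation accumulate at the identity when the rotation number is very well approximated by rationals. Some such hypothesis is needed: Wang, Yu and Zhou \cite{WYZ} have recently constructed smooth mixing pseudo-rotations, and the derivatives of their iterates admit no polynomial bound.

The two theories meet on the boundary of the disc. In their contribution to the 2018 International Congress, Fayad and Krikorian asked for a description of the smooth circle diffeomorphisms which are boundary maps of pseudo-rotations, see Question 9 in \cite{FK2}. The problem is a global one. Indeed, if $g$ has no periodic points, then
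\begin{equation}
\label{cot}
\hat g(x,y):=\big(g(x),\,y/Dg(x)\big)
\end{equation}
extends $g$ to an area preserving map of the infinite half cylinder without periodic points. Any obstruction must therefore use the finiteness of the area.

As far as we know, only partial information was available. Smooth conjugates of irrational rotations are boundary maps, which settles the diophantine case. The examples constructed in \cite{FSa,WYZ} coincide with a rotation on the boundary. When the rotation number is not a Brjuno number, Theorem 1 of \cite{AFLXZ} gives a necessary condition, namely that the iterates of $g$ accumulate at the identity in the $C^\infty$ topology. Below the class $C^2$, Denjoy counterexamples can occur as boundary maps \cite{LWY,WY}, and \cite{WY} also studies rigidity on the boundary in that low regularity.

Our purpose is to give a complete answer for $C^\infty$ pseudo-rotations, with no arithmetic assumption. It is expressed through the {\it growth sequence}
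$$
\Gamma_n(g):=\max\big\{\sup Dg^n,\ \sup Dg^{-n}\big\}.
$$
For a smooth circle diffeomorphism $g$ without periodic points, we prove in Theorem \ref{main} that the following are equivalent.
\begin{itemize}
\item[(i)] $g$ is the boundary map of a smooth pseudo-rotation.
\item[(ii)] $\Gamma_n(g)=O(n^\eps)$ for every $\eps>0$.
\item[(iii)] $\sup|D^rg^{\pm n}|=O(n^\eps)$ for every $r\geq1$ and every $\eps>0$.
\end{itemize}

Condition (ii) should be compared with what holds for arbitrary diffeomorphisms. After the work of Polterovich and Sodin \cite{PS} on the interval, Watanabe \cite{W} proved that $\Gamma_n(g)=o(n^2)$ whenever $g$ has no periodic points, and that this bound is optimal. Thus a pseudo-rotation lowers the admissible exponent from $2$ to $0$, and imposes nothing else.

It follows that, for every Liouville number $\alpha$, the boundary maps form a dense meagre subset of the diffeomorphisms with rotation number $\alpha$. Each diffeomorphism outside this subset forces infinitely many periodic points on all its smooth area preserving extensions, although no twist condition is assumed. It also follows that the iterates of a boundary map always converge smoothly to the identity along the denominators of $\alpha$, in contrast with the interior behaviour found in \cite{WYZ}. In the other direction, the examples of Matsumoto \cite{M}, with the growth estimate of Fidaleo and Suriano \cite{FSu}, provide boundary maps of each of the Krieger types ${\rm II}_\infty$ and ${\rm III}_\lambda$, $\lambda\in[0,1]$.

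Several of our tools are borrowed. The passage from (ii) to (iii) adapts the Schwarzian derivative estimates and the interpolation scheme of \cite{H,Y1} to a setting where the iterates are unbounded. The passage from (i) to (ii) relies on the bound for the area of free discs in \cite{AFLXZ}, and on a recursive inequality of Yoccoz, which we apply along strings of slowly increasing denominators as in \cite{FKh}. Derivative estimates in thin tubes around the boundary orbits also appear in \cite{WY}. The new points are a displacement estimate with the optimal exponent on a collar of polynomial width, and a construction which turns approximate linearisations of $g$ into an exact conjugacy of the open disc.

Here is the layout of the paper. Section \ref{prel} fixes the notation and states the known results on which the main theorem depends. In Section \ref{growth} we show that (ii) implies (iii).

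Section \ref{conj} contains the construction. We place longer and longer Birkhoff averages of $g$ at smaller and smaller distances from the boundary, and obtain an area preserving diffeomorphism $\Phi$ of the open disc. In general $\Phi$ does not extend smoothly to the boundary, but $\Phi^{-1}\circ R_\alpha\circ\Phi$ does, and its boundary map is $g$.

In Section \ref{obst} we prove that (i) implies (ii). The main theorem and its consequences are in Section \ref{char}. Some open questions are listed in Section \ref{out}, and an elementary estimate is deferred to Section \ref{app}.

\section{Preliminaries}
\label{prel}

\subsection{Notation}

Smooth means $C^\infty$, up to the boundary if there is one. Diffeomorphisms are smooth and orientation preserving unless otherwise stated. For a smooth map $u$ we put $\|u\|_r:=\max_{0\leq l\leq r}\sup|D^lu|$, where $|\cdot|$ is the Euclidean norm or the associated operator norm. On $\R$ and on the strip $\R\times[0,1]$ one has the Hadamard inequalities
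\begin{equation}
\label{had}
\|u\|_{r+l}\leq C_{r,k}\,\|u\|_r^{1-l/k}\,\|u\|_{r+k}^{l/k},\qquad 0\leq l\leq k .
\end{equation}

For nonnegative quantities $a,b$ and a parameter $N\to\infty$, the inequality $a\leq b\,N^{c+o(1)}$ means that $a=O(b\,N^{c+\eps})$ for every $\eps>0$. The implied constants may depend on $\eps$, on the maps under consideration and on the order of differentiation.

\subsection{On circle diffeomorphisms}
\label{circ}

Let $\T:=\R/\Z$. We use the same letter for a diffeomorphism $g$ of $\T$ and for a fixed lift to $\R$. Suppose that its rotation number $\alpha$ is irrational. Then $|g^j(x)-x-j\alpha|\leq1$ for all $x$ and $j$. The growth sequence $\Gamma_j=\Gamma_j(g)$ is submultiplicative, and $\log\Gamma_j=\|\log Dg^j\|_0$.

Let $p_n/q_n$ be the convergents of $\alpha$, with $q_0=1$, and put $\alpha_n:=|q_n\alpha-p_n|$. Then
\begin{equation}
\label{cf}
\frac1{2q_{n+1}}\leq\alpha_n\leq\frac1{q_{n+1}},\qquad q_{n+2}\geq2q_n .
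\end{equation}
By a {\it Liouville sequence} we mean a sequence of indices $n\to\infty$ along which $\log q_{n+1}/\log q_n\to\infty$. The number $\alpha$ is {\it Liouville} if such a sequence exists, and {\it diophantine} otherwise. By repeated Euclidean division, each integer $j\geq1$ can be written as
\begin{equation}
\label{ostr}
j=\sum_i b_iq_i,\qquad b_i\in\Z,\quad 0\leq b_iq_i\leq\min\{j,q_{i+1}\},
\end{equation}
with $O(\log 2j)$ nonzero terms.

The periodic function $w_n:=g^{q_n}-\id-p_n$ has no zeros. We set
$$
m_n:=\min|w_n|,\qquad M_n:=\max|w_n|,\qquad U_n:=M_n/m_n .
$$
One has $m_n\leq\alpha_n\leq M_n$, and $M_n\to0$ by the Denjoy theorem. Denote by $V$ the total variation of $\log Dg$ on $\T$. The next estimate is classical.

\begin{lem}
\label{dist}
If $n\geq1$ and $0\leq j\leq q_{n+1}$, then $\Gamma_j\leq e^VU_n$.
\end{lem}
\begin{proof}
Let $I$ be the interval with endpoints $x$ and $x+w_n(x)$. The intervals $g^i(I)$, $0\leq i<q_{n+1}$, have disjoint interiors in $\T$, so the oscillation of $\log Dg^j$ on $I$ is at most $V$. The mean of $Dg^j$ over $I$ is $|w_n(g^j(x))|/|w_n(x)|$, which lies in $[U_n^{-1},U_n]$.
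\end{proof}

We shall use the following deeper facts.

\begin{thm}
\label{known}
Let $g$ be a diffeomorphism of $\T$ with irrational rotation number $\alpha$.
\begin{itemize}
\item[(a)] {\rm(Herman \cite{H}, Yoccoz \cite{Y1})} If $\alpha$ is diophantine, then $g$ is smoothly conjugate to the rotation $R_\alpha$.
\item[(b)] {\rm(Watanabe \cite[Theorem 1]{W})} $\Gamma_j(g)=o(j^2)$.
\item[(c)] {\rm(Yoccoz \cite{Y1}; in this form in \cite[Section 6.1]{FKh})} For each integer $K\geq1$ there is $C>0$ such that, for all large $n$,
$$
M_{n+1}\leq M_n\,\frac{\alpha_{n+1}/\alpha_n+CM_n^K}{1-CM_n^{1/2}},\qquad
m_{n+1}\geq m_n\,\frac{\alpha_{n+1}/\alpha_n-CM_n^K}{1+CM_n^{1/2}} .
$$
\item[(d)] {\rm(Yoccoz \cite{Y2})} $g$ is a $C^\infty$ limit of smooth conjugates of $R_\alpha$.
\end{itemize}
\end{thm}

\subsection{Pseudo-rotations of the disc}
\label{disc}

We normalise the area of the closed unit disc $\D$ to be $1$, and use on $\D\setminus\{0\}$ the coordinates
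$$
(x,y)\in\T\times[0,1)\longmapsto\sqrt{1-y}\;e^{2\pi ix}.
$$
The area becomes $dx\,dy$, the boundary is $\{y=0\}$, and the rotations are $R_\alpha(x,y)=(x+\alpha,y)$. Here too, maps are identified with their lifts.

\begin{defin}
A {\it pseudo-rotation} is an area preserving diffeomorphism $f$ of $\D$ whose only periodic point is $0$. The {\it boundary map} of a diffeomorphism $f$ of $\D$ is the diffeomorphism $g$ of $\T$ given by $f(x,0)=(g(x),0)$.
\end{defin}

The rotation number of a pseudo-rotation is that of its boundary map, and is irrational. If $f$ is a pseudo-rotation with rotation number $\alpha$ and $q\neq0$, then $f^q$ is a pseudo-rotation with rotation number $q\alpha$. The only global information that we need is Lemma 3.1 of \cite{AFLXZ}, applied to a pseudo-rotation or to its inverse.

\begin{thm}[\cite{AFLXZ}]
\label{free}
Let $f$ be a pseudo-rotation with rotation number $\alpha$, and let $B\subset\D$ be an open topological disc with $f(B)\cap B=\emptyset$. Then the area of $B$ is at most ${\rm dist}(\alpha,\Z)$.
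\end{thm}

\section{On diffeomorphisms of subpolynomial growth}
\label{growth}

\noindent
We say that a circle diffeomorphism $g$ has {\it subpolynomial growth} if $\Gamma_j(g)\leq j^{o(1)}$. Throughout this section, $g$ is such a diffeomorphism and its rotation number $\alpha$ is irrational. We put $u_j:=\log Dg^j$ and
$$
\Lambda_r(N):=\max_{0\leq j\leq N}\max\big\{\Gamma_j,\|Dg^j\|_r\big\}\geq1 .
$$
The hypothesis says that $\Lambda_0(N)\leq N^{o(1)}$, and we want the same bound for every $\Lambda_r$. We begin with a rough estimate, proved with the Schwarzian derivative as in \cite{Y1}.

\begin{lem}
\label{rough}
For each $r\geq0$, uniformly in $0\leq j\leq N$,
$$
\|D^ru_j\|_0\leq N^{r/2+o(1)},\qquad \|D^{r+1}g^j\|_0\leq N^{r/2+o(1)} .
$$
\end{lem}
\begin{proof}
Since $Dg^j=e^{u_j}$, the function $D^{r+1}g^j$ is $Dg^j$ times a universal linear combination of products $D^{l_1}u_j\cdots D^{l_s}u_j$, with $l_1,\dots,l_s\geq1$ and $l_1+\dots+l_s=r$. So the second inequality at order $r$ follows from the first one at the orders up to $r$. The case $r=0$ follows from the hypothesis.

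The Schwarzian derivative $S$ satisfies
\begin{equation}
\label{schw}
Sg^j=D^2u_j-\tfrac12(Du_j)^2=\sum_{i=0}^{j-1}(Sg\circ g^i)\,(Dg^i)^2 .
\end{equation}
Hence $\|Sg^j\|_0\leq N^{1+o(1)}$. At a point where $|Du_j|$ is maximal, $D^2u_j$ vanishes. Therefore $\|Du_j\|_0^2\leq2\|Sg^j\|_0$, which gives the case $r=1$.

Assume the assertion up to the order $r+1$, where $r\geq0$, and differentiate \eqref{schw} $r$ times:
$$
D^{r+2}u_j=\tfrac12D^r\big[(Du_j)^2\big]+\sum_{i=0}^{j-1}D^r\big[(Sg\circ g^i)(Dg^i)^2\big].
$$
The first term is a combination of products $D^au_j\,D^bu_j$ with $a,b\geq1$ and $a+b=r+2$, so it is at most $N^{(r+2)/2+o(1)}$. Each of the at most $N$ remaining terms is a combination, with bounded coefficients, of products $D^{l_1+1}g^i\cdots D^{l_s+1}g^i$ with $s\leq r+2$ and $l_1+\dots+l_s=r$. It is thus at most $N^{r/2+o(1)}$. This gives the order $r+2$.
\end{proof}

Following Herman \cite{H}, we consider the averages
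$$
\psi_N:=\frac1N\sum_{j=0}^{N-1}(g^j-j\alpha),\qquad N\geq1 .
$$
They are lifts of diffeomorphisms of $\T$, with $\psi_1=\id$ and
\begin{equation}
\label{psi}
\|\psi_N-\id\|_0\leq1,\qquad \|D\psi_N\|_r\leq\Lambda_r(N),\qquad D\psi_N\geq1/\Lambda_0(N).
\end{equation}
For $q\geq1$, cancelling the common terms gives
$$
\psi_N\circ g^q-\psi_N-q\alpha=\frac1N\sum_{j=0}^{q-1}\big(g^{j+N}-g^j-N\alpha\big),
$$
and so
\begin{equation}
\label{err}
\|\psi_N\circ g^q-\psi_N-q\alpha\|_{r+1}\leq\frac{2q}N\,\Lambda_r(N+q-1).
\end{equation}

\begin{lem}
\label{rigid}
If $\Lambda_r(N)\leq N^{o(1)}$ for some $r\geq0$, then $\|w_n\|_r\leq q_{n+1}^{-1+o(1)}$.
\end{lem}
\begin{proof}
Take $N:=q_{n+1}^2$, $\psi:=\psi_N$ and $v:=\psi\circ g^{q_n}-p_n-\psi$. By \eqref{cf} and \eqref{err},
$$
\|v\|_r\leq\alpha_n+\frac{2q_n}N\Lambda_r(2N)\leq q_{n+1}^{-1+o(1)} .
$$
Since $g^{q_n}-p_n=\psi^{-1}\circ(\psi+v)$, we have
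$$
w_n=v\int_0^1(D\psi^{-1})\circ(\psi+sv)\,ds .
$$
By \eqref{psi} and the formula for the derivatives of an inverse, $\|D\psi^{-1}\|_r$ is bounded by a polynomial in $\Lambda_r(N)$. By the chain rule, the integrand then has $C^r$ norm at most $q_{n+1}^{o(1)}$, uniformly in $s$.
\end{proof}

\begin{thm}
\label{allder}
If $g$ has irrational rotation number and subpolynomial growth, then for every $r\geq0$
$$
\Lambda_r(N)\leq N^{o(1)},\qquad \|g^{q_n}-\id-p_n\|_r\leq q_{n+1}^{-1+o(1)} .
$$
\end{thm}
\begin{proof}
By Lemma \ref{rigid} it is enough to prove the first inequality. It holds for $r=0$. Assume it for some $r$.

For $k\geq2$, Lemma \ref{rough} gives $\|w_n\|_{r+k}=O\big(q_n^{(r+k)/2}\big)$. Interpolating with Lemma \ref{rigid} by means of \eqref{had}, we find
$$
\|w_n\|_{r+2}\leq q_n^{1+r/k}\,q_{n+1}^{-1+2/k+o(1)} .
$$
As $k$ is arbitrary, $\|w_n\|_{r+2}\leq q_n\,q_{n+1}^{-1+o(1)}$. In particular $\|w_n\|_{r+2}\leq q_{n+1}^{o(1)}$. Now
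$$
u_{q_n}=Dw_n\int_0^1\frac{ds}{1+sDw_n},\qquad 1+sDw_n\geq1/\Gamma_{q_n},
$$
so that $\|u_{q_n}\|_{r+1}\leq q_n\,q_{n+1}^{-1+o(1)}$. Thus, given $\eps\in(0,1)$, there is $C_\eps$ with
$$
\|u_{q_i}\|_{r+1}\leq C_\eps\,q_i\,q_{i+1}^{\eps-1},\qquad i\geq0 .
$$

Let $1\leq j\leq N$ be written as in \eqref{ostr}. By the chain rule, $u_j$ is a sum containing, for each $i$, exactly $b_i$ functions of the form $u_{q_i}\circ g^l$ with $0\leq l<j$. The derivatives of such a function up to the order $r+1$ involve only the derivatives of $Dg^l$ up to the order $r$. Hence
$$
\|u_j\|_{r+1}\leq C\,C_\eps\,\Lambda_r(N)^{r+1}\sum_ib_iq_i\,q_{i+1}^{\eps-1},
$$
where $C$ depends only on $r$. By \eqref{ostr}, each term of the sum is at most $(b_iq_i)^\eps\leq N^\eps$, and only $O(\log2N)$ terms are nonzero. Since $\eps$ is arbitrary, $\|u_j\|_{r+1}\leq N^{o(1)}$ uniformly in $j\leq N$. Differentiating $Dg^j=e^{u_j}$, we conclude that $\Lambda_{r+1}(N)\leq N^{o(1)}$.
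\end{proof}

\section{A class of singular conjugacies}
\label{conj}

\noindent
In this section we extend a diffeomorphism of subpolynomial growth to the disc. The conjugacies involved may blow up polynomially at the boundary, whereas the errors vanish there to infinite order. We first introduce a language for this.

\begin{defin}
A smooth function on a strip $\R\times(0,y_0)$, $1$-periodic in $x$, is {\it moderate} if the function and each of its partial derivatives is $O(y^{-C})$ as $y\to0$, with $C$ depending on the derivative. It is {\it flat} if they are all $O(y^k)$ for every $k$.

A smooth map $\Psi=(\Psi_1,\Psi_2):\R\times(0,y_0)\to\R\times(0,\infty)$ is {\it admissible} if $\Psi-\id$ is $1$-periodic in $x$ and moderate, and if there is $C\geq1$ such that $y^C\leq\Psi_2(x,y)\leq y^{1/C}$ for all small $y$. For admissible maps we write $\Psi\equiv\Psi'$ if $\Psi-\Psi'$ is flat.
\end{defin}

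Only the behaviour for small $y$ matters, so admissible maps can be composed after decreasing $y_0$.

\begin{lem}
\label{calc}
A composition of admissible maps is admissible. If $\Psi,\Psi',\Theta$ are admissible and $\Psi\equiv\Psi'$, then $\Psi\circ\Theta\equiv\Psi'\circ\Theta$ and $\Theta\circ\Psi\equiv\Theta\circ\Psi'$.
\end{lem}
\begin{proof}
By the chain rule and the two bounds on $\Theta_2$, the function $u\circ\Theta$ is moderate if $u$ is moderate, and flat if $u$ is flat. This gives all the assertions but the last. For that one, put $\Psi^s:=s\Psi+(1-s)\Psi'$ and write
$$
\Theta\circ\Psi-\Theta\circ\Psi'=\Big(\int_0^1D\Theta\circ\Psi^s\,ds\Big)(\Psi-\Psi').
$$
The maps $\Psi^s$ are admissible with constants independent of $s$, so the integral is moderate. The product of a moderate function and a flat one is flat.
\end{proof}

The next lemma joins the averages $\psi_N$ into a path. At the parameter $t$, the length $N$ of the average is larger than any power of $1/t$. Theorem \ref{allder} allows us to do this while keeping the derivatives polynomially bounded in $1/t$.

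\begin{lem}
\label{path}
Let $g$ have irrational rotation number $\alpha$ and subpolynomial growth, and let $0<\delta\leq1/2$. There is a smooth function $(x,t)\mapsto\phi_t(x)$ on $\R\times(0,1)$, with $\phi_t-\id$ $1$-periodic, such that
\begin{itemize}
\item[(a)] $|\partial_t^a\partial_x^b(\phi_t(x)-x)|\leq C_{a,b}\,t^{-a-1/4}$ for all $a,b\geq0$;
\item[(b)] $t^{1/2}\leq\partial_x\phi_t(x)\leq t^{-1/2}$;
\item[(c)] $e(x,t):=\phi_t(g(x))-\phi_t(x)-\alpha$ is flat;
\item[(d)] $\phi_t=\id$ for $t\geq\delta$, and $\int_0^\delta(\phi_t(x)-x)\,dt=0$ for all $x$.
\end{itemize}
\end{lem}
\begin{proof}
Fix a smooth function $\beta$ supported in $(\delta/2,\delta)$ with $\int\beta=1$. By Theorem \ref{allder} we can choose integers $l_1<l_2<\cdots$ such that
$$
\Lambda_A(2^{Al})\leq2^{l/4}\qquad\text{for } l\geq l_A,\ A=1,2,\dots
$$
We take $l_1$ so large that $t_0:=2^{1-l_1}$ satisfies $t_0\leq\delta/2$ and $2t_0^{1/2}\|\beta\|_0\leq1/4$. Put $N_l:=1$ for $0\leq l<l_1$, and $N_l:=2^{Al}$ for $l_A\leq l<l_{A+1}$. From \eqref{psi}, and from \eqref{err} with $q=1$, we get for all $r$ and $k$
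\begin{equation}
\label{dyad}
\begin{gathered}
2^{-l/4}\leq D\psi_{N_l}\leq2^{l/4},\qquad \|\psi_{N_l}-\id\|_r=O(2^{l/4}),\\
\|\psi_{N_l}\circ g-\psi_{N_l}-\alpha\|_r=O(2^{-kl}).
\end{gathered}
\end{equation}

Let $\chi\geq0$ be smooth and supported in $(1/2,2)$, with $\sum_{l\geq0}\chi(2^lt)=1$ on $(0,1)$. Define
$$
\theta_t:=\sum_{l\geq0}\chi(2^lt)\,\psi_{N_l}.
$$
For a given $t$ this is a convex combination of at most two maps, whose indices satisfy $1/(2t)<2^l<2/t$. In particular $\theta_t=\id$ for $t\geq t_0$. Each derivative in $t$ produces a factor $O(1/t)$. Therefore \eqref{dyad} shows that $\theta_t$ satisfies (a) and (c). It satisfies (b) because $(2/t)^{1/4}\leq t^{-1/2}$ for $t\leq1/2$.

By (a), the periodic function $c(x):=\int_0^{t_0}(\theta_t(x)-x)\,dt$ is smooth, and by (b) we have $|Dc|\leq2t_0^{1/2}$. Set $\phi_t:=\theta_t-\beta(t)\,c$. Then (d) holds. The correction is confined to $t\in(\delta/2,\delta)$, so (a) and (c) persist. For these values of $t$ we have $|\partial_x\phi_t-1|\leq1/4$ and $t\leq1/2$, so (b) persists too.
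\end{proof}

\begin{thm}
\label{ext}
Let $g$ have irrational rotation number $\alpha$ and subpolynomial growth, and let $0<\delta\leq1/2$. There is an area preserving diffeomorphism $\Phi$ of the open disc, equal to the identity outside the collar $\{y<\delta\}$, with the following property.

If a diffeomorphism $F$ of $\D$ has the same infinite jet as $R_\alpha$ along the boundary, then $\Phi^{-1}\circ F\circ\Phi$ extends to a diffeomorphism of $\D$ with boundary map $g$. In particular, $\Phi^{-1}\circ R_\alpha\circ\Phi$ extends to a pseudo-rotation with boundary map $g$.
\end{thm}
\begin{proof}
Take $\phi_t$ from Lemma \ref{path}, and define on $\R\times(0,1)$
$$
\eta(x,t):=\int_0^t\partial_x\phi_s(x)\,ds,
$$
$$
P(x,t):=(\phi_t(x),t),\qquad Q(x,t):=(x,\eta(x,t)).
$$
By (a), one may differentiate under the integral any number of times, and $\eta$ is smooth and moderate. By (b), it is strictly increasing in $t$, and $\frac23t^{3/2}\leq\eta\leq2t^{1/2}$. By (d), $\eta(x,t)=t$ for $t\geq\delta$.

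Hence $P$ and $Q$ are admissible diffeomorphisms of $\R\times(0,1)$, equal to the identity for $t\geq\delta$. They have the same Jacobian $\partial_x\phi_t(x)$. This is at least $t^{1/2}$, so the formula for the derivatives of an inverse shows that $P^{-1}$ and $Q^{-1}$ are admissible too. The map
$$
\Phi:=P\circ Q^{-1}
$$
has Jacobian $1$. It defines a diffeomorphism of the open disc which is the identity outside $\{y<\delta\}$.

Let $\bar g(x,t):=(g(x),t)$, and let $\hat g$ be as in \eqref{cot}. The maps $\bar g$, $\hat g$ and $R_\alpha$ are admissible. Since $\partial_xe(x,s)=(\partial_x\phi_s)(g(x))Dg(x)-\partial_x\phi_s(x)$, we have
\begin{align*}
(P\circ\bar g-R_\alpha\circ P)(x,t)&=\big(e(x,t),\,0\big),\\
(Q\circ\bar g-\hat g\circ Q)(x,t)&=\Big(0,\ \frac1{Dg(x)}\int_0^t\partial_xe(x,s)\,ds\Big).
\end{align*}
Both right hand sides are flat by (c). So $P\circ\bar g\equiv R_\alpha\circ P$ and $Q\circ\bar g\equiv\hat g\circ Q$.

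By the Taylor formula, the appropriate lift of $F$ near the boundary is admissible and satisfies $F\equiv R_\alpha$. Lemma \ref{calc} now gives
$$
\Phi^{-1}\circ F\circ\Phi\equiv Q\circ P^{-1}\circ R_\alpha\circ P\circ Q^{-1}\equiv Q\circ\bar g\circ Q^{-1}\equiv\hat g .
$$
A flat function extends smoothly to $\{y=0\}$, with zero jet. Thus $\Phi^{-1}\circ F\circ\Phi$ extends to a smooth map of $\D$ which has the jet of $\hat g$ along the boundary. The extension is bijective and has invertible differential everywhere, so it is a diffeomorphism. Its boundary map is $g$.

If $F=R_\alpha$, the extension preserves the area and $0$ is its only periodic point in the open disc. It has none on the boundary because $\alpha$ is irrational.
\end{proof}

\section{The obstruction at the boundary}
\label{obst}

\noindent
We turn to the converse. In this section $f$ is a pseudo-rotation, lifted to $\R\times[0,1)$, with boundary map $g$ and rotation number $\alpha$. The derivatives of $f^q$ need not be polynomially bounded on the whole disc, but they are on a collar of polynomial width. The following lemma is proved in Section \ref{app}.

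\begin{lem}
\label{collar}
There are constants $c_k$, $k\geq1$, such that for all large $q$ and all $z=(x,y)$ in the strip $\Sigma_q:=\R\times[0,q^{-14}]$,
$$
|f^q(z)-f^q(x,0)|\leq2q^{-8},\qquad |D^kf^q(z)|\leq q^{c_k}\quad(k\geq1).
$$
\end{lem}

When $q_{n+1}$ is much larger than $q_n$, this collar is wide enough for Theorem \ref{free} to give a nearly optimal bound on the displacement of $f^{q_n}$. To this end we use discs which are thin in the direction of the displacement and long in the transverse direction.

\begin{prop}
\label{displ}
Along any Liouville sequence, $\|w_n\|_r\leq q_{n+1}^{-1+o(1)}$ for every $r\geq0$.
\end{prop}
\begin{proof}
Write $q:=q_n$ and $N:=q_{n+1}$, so that $q\leq N^{o(1)}$ along the sequence. On $\Sigma_q$ consider the $1$-periodic map
$$
W(z):=f^q(z)-z-(p_n,0),\qquad d:=\|W\|_0 ,
$$
all norms of $W$ being taken on $\Sigma_q$. We have $W(x,0)=(w_n(x),0)$. By \eqref{cf} and Lemma \ref{collar},
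$$
\frac1{2N}\leq M_n\leq d\leq M_n+3q^{-8},
$$
so $d\to0$. Moreover $\|W\|_k\leq N^{o(1)}$ for each $k$. We apply \eqref{had} to $z\mapsto W(q^{-14}z)$ on $\R\times[0,1]$, and obtain for $k>r$
$$
\|W\|_r\leq C\,q^{14r}\,d^{1-r/k}\,\|W\|_k^{r/k}\leq d\,N^{r/k+o(1)} .
$$
Since $k$ is arbitrary,
\begin{equation}
\label{slow}
\|W\|_r\leq d\,N^{o(1)}\qquad\text{for every } r .
\end{equation}
It remains to prove that $d\leq N^{-1+o(1)}$.

Choose $z_0\in\Sigma_q$ and a unit vector $\nu$ with $W(z_0)=d\,\nu$. Put
$$
s:=\tfrac12\min\big\{q^{-14},\ d/\|W\|_1\big\}.
$$
By \eqref{slow}, $1/s\leq N^{o(1)}$. For one of the two points $z_1=z_0\pm(0,s/2)$, the open round disc $B'$ with centre $z_1$ and radius $s/2$ lies in $\Sigma_q$. On $B'$ we have $|W-d\,\nu|\leq s\|W\|_1\leq d/2$, and hence $\langle W,\nu\rangle\geq d/2$. Let
$$
B:=\big\{z\in B' : |\langle z-z_1,\nu\rangle|<d/4\big\}.
$$
This set is open and convex, and contains a rectangle with sides $s/2$ and $\min\{s,d\}/2$.

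If $z\in B$, then $\langle z+W(z)-z_1,\nu\rangle>d/4$, so $z+W(z)\notin B$. For large $n$ we have $s+d<1$. Then $B$ projects injectively to $\D$, and $z+W(z)$ does not lie in any translate $B+(m,0)$ with $m\in\Z\setminus\{0\}$ either. So the projection of $B$ is an open topological disc which is disjoint from its image under $f^q$. Theorem \ref{free}, applied to $f^q$, yields
$$
s\min\{s,d\}\leq4\alpha_n\leq4/N .
$$
For large $n$ we have $s^2>4/N$. The minimum is therefore $d$, and $d\leq4/(sN)\leq N^{-1+o(1)}$.
\end{proof}

An upper bound for the displacement in the $C^2$ norm also prevents it from being too small anywhere.

\begin{lem}
\label{lower}
For every $n\geq1$, $U_n\leq16\,\big(\|w_n\|_2/\alpha_n\big)^2$.
\end{lem}
\begin{proof}
Put $b:=\|w_n\|_2$ and $\ell:=(m_n/b)^{1/2}\leq1$, and let $|w_n(x_0)|=m_n$. Since $Dw_n(x_0)=0$, we have $|w_n|\leq2m_n$ on $[x_0-\ell,x_0+\ell]$.

Let $G:=\id+w_n$ and $k:=\lceil1/\alpha_n\rceil\leq2/\alpha_n$. The rotation number of $G^k$ has modulus $k\alpha_n>1$, so $|G^k(x_0)-x_0|>1\geq\ell$. If we had $2m_nk\leq\ell$, induction would give $|G^i(x_0)-x_0|\leq2m_ni\leq\ell$ for all $i\leq k$, a contradiction. Hence $4m_n/\alpha_n\geq\ell$, that is $m_n\geq\alpha_n^2/(16b)$. As $M_n\leq b$, the lemma follows.
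\end{proof}

So far we control $U_n$ only when $q_{n+1}$ is much larger than $q_n$. The inequalities of Yoccoz carry this control across all the other indices.

\begin{thm}
\label{nec}
The boundary map of a pseudo-rotation has subpolynomial growth.
\end{thm}
\begin{proof}
If $\alpha$ is diophantine, $\Gamma_j$ is bounded by Theorem \ref{known}(a). Suppose that $\alpha$ is Liouville, and fix $\eps\in(0,1/8)$. There is an integer $A\geq2$ such that
\begin{equation}
\label{gap}
\|w_n\|_2\leq\alpha_n^{1-\eps}\qquad\text{whenever } n\geq A\text{ and } q_{n+1}\geq q_n^A .
\end{equation}
Otherwise, choosing one counterexample for each $A$, we would get a Liouville sequence which contradicts Proposition \ref{displ}. Call $n$ a {\it gap} if $n\geq A$ and $q_{n+1}\geq q_n^A$. There are infinitely many gaps, and Lemma \ref{lower} gives
\begin{equation}
\label{ugap}
U_n\leq16\,\alpha_n^{-2\eps}\qquad\text{if $n$ is a gap.}
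\end{equation}

For large $n$, let $n^*$ be the largest gap not exceeding $n$. Note that $n^*\to\infty$ with $n$. We claim that
\begin{equation}
\label{claim}
U_n\leq32\,\alpha_{n^*}^{-2\eps}\qquad\text{for all large } n .
\end{equation}
We fix a large gap $n^*$ and argue by induction on $n$, up to the next gap. The case $n=n^*$ is \eqref{ugap}. Let $n>n^*$, and assume $U_i\leq32\alpha_{n^*}^{-2\eps}$ for $n^*\leq i<n$. For these $i$,
$$
M_i\leq U_i\alpha_i\leq32\,\alpha_i^{1-2\eps}\leq\alpha_i^{1/2}.
$$
Since $i+1$ is not a gap, \eqref{cf} gives
$$
M_i^{2A}\leq\alpha_i^A\leq q_{i+1}^{-A}\leq q_{i+2}^{-1}\leq2\alpha_{i+1}.
$$
Theorem \ref{known}(c), with $K=2A$, now yields
$$
\frac{U_{i+1}}{U_i}\leq\frac{1+2C\alpha_i}{1-2C\alpha_i}\cdot\frac{1+C\alpha_i^{1/4}}{1-C\alpha_i^{1/4}}\leq\exp\big(C'\alpha_i^{1/4}\big),
$$
where $C$ and $C'$ depend only on $g$ and $A$. By \eqref{cf} the series $\sum\alpha_i^{1/4}$ converges, so $\exp\big(C'\sum_{i\geq n^*}\alpha_i^{1/4}\big)\leq2$ for large $n^*$. Thus $U_n\leq2U_{n^*}$, which proves \eqref{claim}.

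Let now $j$ be large, with $q_n\leq j<q_{n+1}$. By \eqref{cf},
\begin{equation}
\label{prev}
32\,\alpha_{n-1}^{-2\eps}\leq64\,j^{2\eps}.
\end{equation}
There are three cases.

If $n$ is not a gap, then $n^*\leq n-1$. Lemma \ref{dist}, \eqref{claim} and \eqref{prev} give $\Gamma_j\leq64e^Vj^{2\eps}$.

If $n$ is a gap and $j\geq\alpha_n^{-1/2}$, then Lemma \ref{dist} and \eqref{ugap} give $\Gamma_j\leq16e^Vj^{4\eps}$.

If $n$ is a gap and $j<\alpha_n^{-1/2}$, write $j=bq_n+i$ with $0\leq i<q_n$. By \eqref{gap} we have $\log\Gamma_{q_n}\leq2\|Dw_n\|_0\leq2\alpha_n^{1-\eps}$, so that $(\Gamma_{q_n})^b\leq\exp\big(2\alpha_n^{1/2-\eps}\big)\leq2$. Lemma \ref{dist}, \eqref{claim} and \eqref{prev} then give
$$
\Gamma_j\leq(\Gamma_{q_n})^b\,\Gamma_i\leq2e^VU_{n-1}\leq128e^Vj^{2\eps}.
$$

Hence $\Gamma_j=O(j^{4\eps})$, and $\eps$ is arbitrarily small.
\end{proof}

\section{The boundary maps of pseudo-rotations}
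\label{char}

\noindent
We can now answer the question of Fayad and Krikorian.

\begin{thm}
\label{main}
For an orientation preserving $C^\infty$ diffeomorphism $g$ of the circle, the following are equivalent.
\begin{itemize}
\item[(i)] $g$ is the boundary map of a $C^\infty$ pseudo-rotation of the disc.
\item[(ii)] $g$ has no periodic points, and $\log\Gamma_n(g)/\log n\to0$.
\item[(iii)] $g$ has no periodic points, and $\|D^rg^{\pm n}\|_0=O(n^\eps)$ for every $r\geq1$ and every $\eps>0$.
\end{itemize}
In this case $\|g^{q_n}-\id-p_n\|_r\leq q_{n+1}^{-1+o(1)}$ for every $r$, and the pseudo-rotation can be chosen smoothly conjugate to a rotation in the open disc.
\end{thm}
\begin{proof}
Theorem \ref{nec} shows that (i) implies (ii), and Theorem \ref{ext} gives the converse. Theorem \ref{allder}, applied to $g$ and to $g^{-1}$, shows that (ii) implies (iii), and (ii) is the case $r=1$ of (iii). The last two assertions are contained in Theorems \ref{allder} and \ref{ext}.
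\end{proof}

The necessity of (ii) can be read as an existence theorem for periodic points.

\begin{cor}
\label{perpts}
Let $g$ be a diffeomorphism of $\T$ without periodic points, such that $\limsup\log\Gamma_n(g)/\log n>0$. Then every area preserving diffeomorphism $f$ of $\D$ with boundary map $g$ has infinitely many periodic points.
\end{cor}
\begin{proof}
By Poincar\'e recurrence and the Brouwer plane translation theorem, $f$ has an interior fixed point. After a conjugacy by an area preserving diffeomorphism which is the identity near the boundary, this point is $0$. By Theorem \ref{main}, $f$ has another periodic point, necessarily interior. An area preserving homeomorphism of the open annulus which is isotopic to the identity and has a periodic point has infinitely many, by a theorem of Franks \cite{Fr1,Fr2}.
\end{proof}

For an irrational $\alpha$, let $\cF_\alpha$ be the space of diffeomorphisms of $\T$ with rotation number $\alpha$. It is completely metrisable in the $C^\infty$ topology. Let $\cB_\alpha\subset\cF_\alpha$ consist of the boundary maps of pseudo-rotations. If $\alpha$ is diophantine, then $\cB_\alpha=\cF_\alpha$. This equality fails for all other $\alpha$, and the hypothesis of Corollary \ref{perpts} is then generic.

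\begin{cor}
\label{generic}
For every Liouville number $\alpha$, the set $\cB_\alpha$ is dense and meagre in $\cF_\alpha$. It contains diffeomorphisms which are not $C^1$ conjugate to $R_\alpha$.
\end{cor}
\begin{proof}
Smooth conjugates of $R_\alpha$ have bounded growth sequence, so density follows from Theorem \ref{known}(d). In the rest of the proof $p/q=p_n/q_n$, where $n$ runs through a Liouville sequence.

The sets
$$
O_L:=\big\{g\in\cF_\alpha : M_i(g)>\alpha_i^{1/2}\text{ for some } i\geq L\big\}
$$
are open, and their intersection is disjoint from $\cB_\alpha$ by Theorem \ref{main}. To prove meagreness, we show that the closure of each $O_L$ contains every smooth conjugate $h\circ R_\alpha\circ h^{-1}$, and therefore all of $\cF_\alpha$.

Put $c:=\alpha_n^{1/4}$ and $\kappa_t(x):=x+t+c\sin2\pi qx$. For large $n$ this is a diffeomorphism commuting with $R_{p/q}$. Its rotation number depends continuously on $t$ and differs from $t$ by at most $c$. So it equals $\alpha-p/q$ for some $t$ with $|t|\leq c+\alpha_n$. For this $t$, the map $\gamma_n:=R_{p/q}\circ\kappa_t$ belongs to $\cF_\alpha$. It tends to $R_\alpha$, because $cq^r\to0$ for each $r$. The function $\kappa_t-\id$ has constant sign, and $\gamma_n^q-p=\kappa_t^q$. Hence $M_n(\gamma_n)\geq\|\kappa_t-\id\|_0\geq c$, and for large $n$
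$$
M_n(h\circ\gamma_n\circ h^{-1})\geq c\min Dh>\alpha_n^{1/2}.
$$

For the last assertion we use successive conjugations, keeping track of the growth sequence as in the proof of Proposition 3.1 of \cite{FSu}. The diffeomorphism $k_q(x):=x+(4\pi q)^{-1}\sin2\pi qx$ commutes with $R_{p/q}$, and each derivative of $k_q^{\pm1}$ is bounded by a power of $q$. Hence $k_q\circ R_\alpha\circ k_q^{-1}\to R_\alpha$. We set $h_0:=\id$, $h_{i+1}:=h_i\circ k_q$ with $q$ depending on $i$, and $g_i:=h_i\circ R_\alpha\circ h_i^{-1}$. Whatever the choices,
$$
2^{-i}\leq Dh_i\leq(3/2)^i=Dh_i(0),\qquad Dg_i^j(h_i(x))=\frac{Dh_i(x+j\alpha)}{Dh_i(x)} .
$$
Since $Dh_i$ takes the value $1$, it follows that $(3/2)^i\leq\sup_j\Gamma_j(g_i)\leq3^i$.

Start with $J_0:=0$. Given $g_i$ and $J_i$, take $J_{i+1}>\max\{J_i,\exp3^{i+1}\}$ such that $\Gamma_j(g_i)\geq(3/2)^i-1$ for some $j\leq J_{i+1}$. Then take $q$ so large that $g_{i+1}$ is within $2^{-i-1}$ of $g_i$ in a fixed complete metric on $\cF_\alpha$, and $|\Gamma_j(g_{i+1})-\Gamma_j(g_i)|\leq2^{-i-1}$ for $j\leq J_{i+1}$. The limit $g$ satisfies $|\Gamma_j(g)-\Gamma_j(g_i)|\leq1$ for $j\leq J_{i+1}$. Its growth sequence is thus unbounded, so $g$ is not $C^1$ conjugate to $R_\alpha$. For $i\geq1$ and $J_i<j\leq J_{i+1}$ we have $\Gamma_j(g)\leq3^i+1\leq\log j+1$, so $g\in\cB_\alpha$.
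\end{proof}

Preservation of the area does not even force the boundary map to preserve a $\sigma$-finite measure equivalent to the Lebesgue measure.

\begin{cor}
\label{types}
Let $\alpha$ be an irrational number such that, for all $a>1$ and $k\geq1$, the inequality $|\alpha-p/q|<a^{-q^k}$ has infinitely many rational solutions. Then $\cB_\alpha$ contains diffeomorphisms of each of the Krieger types ${\rm II}_\infty$ and ${\rm III}_\lambda$, $\lambda\in[0,1]$, with respect to the Lebesgue measure.
\end{cor}
\begin{proof}
Proposition 3.1 of \cite{FSu}, which refines the construction in \cite{M}, provides $g\in\cF_\alpha$ of any of these types with $\Gamma_n(g)=o(\log n)$. Apply Theorem \ref{main}.
\end{proof}

Finally, the freedom in the choice of $F$ in Theorem \ref{ext} lets us prescribe the interior dynamics together with the boundary map.

\begin{cor}
\label{wm}
A circle diffeomorphism is the boundary map of a weakly mixing pseudo-rotation if and only if it has subpolynomial growth and a Liouville rotation number.
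\end{cor}
\begin{proof}
If the rotation number is diophantine, the boundary is accumulated by invariant circles, by Herman's last geometric theorem \cite{FK1}. This excludes ergodicity, and with Theorem \ref{main} it proves necessity.

For a Liouville number $\alpha$, Fayad and Saprykina construct a weakly mixing pseudo-rotation $F$ with rotation number $\alpha$, as a $C^\infty$ limit of maps each of which equals a rotation near the boundary (Section 5 of \cite{FSa}). So $F$ has the jet of $R_\alpha$ along the boundary. The extension of $\Phi^{-1}\circ F\circ\Phi$ given by Theorem \ref{ext} is then a pseudo-rotation with the prescribed boundary map, and is measure theoretically isomorphic to $F$.
\end{proof}

The mixing pseudo-rotations of Theorem B in \cite{WYZ} also have the jet of a rotation along the boundary. Hence, for the numbers $\alpha$ covered by that theorem, every element of $\cB_\alpha$ is the boundary map of a mixing pseudo-rotation.

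\section{Outlook}
\label{out}

\noindent
We mention three questions which our arguments leave open.
\begin{itemize}
\item[(a)] Which analytic circle diffeomorphisms bound analytic pseudo-rotations? Subpolynomial growth is necessary, but the construction in Section \ref{conj} depends on partitions of unity and on flat errors.
\item[(b)] For a pseudo-rotation of class $C^k$ with $k$ finite, how large can $\limsup\log\Gamma_n(g)/\log n$ be? The proof of Proposition \ref{displ} uses derivatives of arbitrarily high order.
\item[(c)] Is every pseudo-rotation conjugate, by an area preserving diffeomorphism of the open disc, to a pseudo-rotation which has the jet of a rotation along the boundary? This would be a converse to Theorem \ref{ext}.
\end{itemize}

\section{Appendix}
\label{app}

\noindent
Here we prove Lemma \ref{collar}, with the notation of Section \ref{obst}.

\begin{proof}[Proof of Lemma \ref{collar}]
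Since $f$ preserves the area and the boundary,
$$
Df(x,0)=\begin{pmatrix}Dg(x)&\tau(x)\\0&1/Dg(x)\end{pmatrix}
$$
for a bounded function $\tau$. So $Df^j(x,0)$ is triangular, with diagonal entries $(Dg^j(x))^{\pm1}$ and upper right entry
$$
\sum_{i=0}^{j-1}Dg^{j-i-1}\big(g^{i+1}(x)\big)\,\frac{\tau(g^i(x))}{Dg^i(x)} .
$$
By Theorem \ref{known}(b), all the entries are $O(q^5)$ when $0\leq j\leq q$. For large $q$ we thus have
$$
|Df^j(x,0)|\leq L:=q^6,\qquad 0\leq j\leq q,\quad x\in\R .
$$
Let $C$ bound $|D^2f|$ on $\R\times[0,1/2]$. For large $q$, every $z=(x,y)\in\Sigma_q$ satisfies
\begin{equation}
\label{small}
4CqL^2y\leq1,\qquad 2Ly\leq2q^{-8}\leq1/2 .
\end{equation}
Put $z_j:=f^j(z)$, $z_j^0:=f^j(x,0)$ and $\zeta_j:=z_j-z_j^0$. For $0\leq i\leq j\leq q$ let $A_{j,i}:=Df^{j-i}(z_i^0)$, so that $|A_{j,i}|\leq L$.

We first show that $|\zeta_j|\leq2Ly$ for $j\leq q$. If this holds for all $i<j$, then $\zeta_{i+1}=Df(z_i^0)\zeta_i+\rho_i$ with $|\rho_i|\leq4CL^2y^2$. By \eqref{small},
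$$
|\zeta_j|=\Big|A_{j,0}\zeta_0+\sum_{i=0}^{j-1}A_{j,i+1}\rho_i\Big|\leq Ly+4CqL^3y^2\leq2Ly .
$$
This proves the first inequality of the lemma. It also shows that $z_0,\dots,z_q$ lie in $\R\times[0,1/2]$, and that $|Df(z_l)-Df(z_l^0)|\leq2CLy$ for $l\leq q$.

Next, for $0\leq i\leq j\leq q$,
$$
Df^{j-i}(z_i)=A_{j,i}+\sum_{l=i}^{j-1}A_{j,l+1}\big(Df(z_l)-Df(z_l^0)\big)Df^{l-i}(z_i).
$$
By induction on $j$ and \eqref{small},
\begin{equation}
\label{first}
|Df^{j-i}(z_i)|\leq L+q\cdot L\cdot2CLy\cdot2L\leq2L .
\end{equation}

Finally we prove, by induction on $k$, that $|D^kf^j(z)|\leq q^{c_k}$ for all $j\leq q$. The case $k=1$ follows from \eqref{first}. For $k\geq2$ the chain rule gives
$$
D^kf^{i+1}(z)=Df(z_i)\,D^kf^i(z)+T_i ,
$$
where $T_i$ is a universal polynomial in $D^2f(z_i),\dots,D^kf(z_i)$ and in the derivatives $Df^i(z),\dots,D^{k-1}f^i(z)$. The former are bounded, and the latter are bounded by a power of $q$ by the inductive hypothesis. Since
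$$
D^kf^j(z)=\sum_{i=0}^{j-1}Df^{j-i-1}(z_{i+1})\,T_i ,
$$
the bound at order $k$ follows from \eqref{first}.
\end{proof}

\end{document}
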